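\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Dt}{\mathbf{D}_t}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title{Local existence for water waves with angled crests\\ in any dimension}
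\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove local existence and uniqueness for the free boundary Euler equations, in any dimension, when the free surface has acute edges, vertices and conical points. The fluid is a bounded drop or an infinitely deep ocean. The initial velocity is any irrotational field which is smooth up to the boundary, or a rotational one under a stability condition. The range of angles is sharp up to the endpoint. Results of this kind were known only for two-dimensional irrotational flows. The proof uses no conformal map, and rests on the elliptic problem satisfied by the material derivative of the pressure.
\end{abstract}

\section{Introduction}

Let $n\geq2$, and let an incompressible fluid occupy at time $t$ a domain $\Omega_t\subset\R^n$. Its velocity $v$ and its pressure $p$ obey
\begin{equation*}\tag{E}\label{E}
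\Dt v=-\nabla p-ge_n,\qquad \dive v=0\qquad\text{in }\Omega_t,
\end{equation*}
where $\Dt=\partial_t+v\cdot\nabla$. There is no surface tension, so that
\begin{equation*}\tag{BC}\label{BC}
\Omega_t\text{ is transported by the flow of }v,\qquad p=0\text{ on }\partial\Omega_t.
\end{equation*}
The initial domain $\Omega=\Omega_0$ is connected, and of one of two kinds. A \emph{drop} is a bounded domain, contained in a strip $\{|x_n|<\ell\}$. An \emph{ocean} satisfies $\{x_n<-\ell\}\subset\Omega\subset\{x_n<\ell\}$, and is either periodic in the horizontal variables or equal to $\{x_n<0\}$ outside a compact set. For an ocean we take $g>0$, and we add to~\eqref{BC} the condition $p+gx_n=o(|x_n|)$, uniformly as $x_n\to-\infty$. The surface need not be a graph.

We are interested in surfaces with crests. We call $\Omega$ \emph{acute} if each $x^*\in\partial\Omega$ is of one of the following types.
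\begin{itemize}
\item[(i)] Near $x^*$, $\Omega=\{f_1>0,\dots,f_\nu>0\}$, where the $f_i$ are smooth, vanish at $x^*$, and have independent gradients with $\nabla f_i\cdot\nabla f_j<0$ for $i\neq j$. In other words, all dihedral angles are less than $\pi/2$. This covers smooth points ($\nu=1$), edges and vertices.
\item[(ii)] Near $x^*$, $\Omega$ is the image of a cone by a smooth diffeomorphism which sends the vertex to $x^*$ and whose differential there is the identity. The section of the cone is a smooth connected domain of the unit sphere, with first Dirichlet eigenvalue larger than $2n$. For a circular cone, this means a half-angle less than $\arccos(1/\sqrt n)$.
\end{itemize}
In $\R^3$, examples are a thin lens, a regular tetrahedron, and an ocean carrying sharp peaks or curved ridges. We write $\cS$ for the smooth part of $\partial\Omega$ and $\cL=\partial\Omega\setminus\cS$ for the crests.

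For smooth surfaces, the Cauchy problem was solved by Wu (\cite{Wu97,Wu99}), then by Lannes over a bottom (\cite{Lannes}), and by Lindblad (\cite{Lindblad}) and Coutand and Shkoller (\cite{CS}) with vorticity. We refer to Ifrim, Pineau, Tataru and Taylor (\cite{IPTT}) for the theory at low regularity. In all these works the surface is at least $C^1$, and the Taylor coefficient $a=-\nabla_Np$, with $N$ the outward unit normal, has a positive lower bound.

Both properties fail at a crest. Kinsey and Wu (\cite{KW}) found an a priori estimate that allows for this, and Wu (\cite{Wu19}) deduced well-posedness in a class containing corners of angle less than $\pi/2$. Agrawal showed that these corners are rigid (\cite{Ag20}), and extended the theory to zero gravity and to drops (\cite{Ag23}). C\'ordoba, Enciso and Grubic (\cite{CEG1,CEG2}) constructed a second class of solutions, whose angles change with time. All of these results concern irrotational flows in the plane, and use the Riemann map or Cauchy integrals on the interface. The three-dimensional problem is raised in~\cite{CEG1}. Explicit flows with a linear velocity field are classical (see Longuet-Higgins, \cite{LH}), but we know of no Cauchy theory for crests in dimension three, nor with vorticity in any dimension. The purpose of this paper is to provide one.

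Set
\[\kappa(x)=\frac1{\ell+1-x_n},\qquad \rho(x)=c_0\min\big(\dist(x,\cL),\,1/\kappa(x)\big),\]
with $c_0>0$ a small constant. The function $\kappa$ only matters at great depth, and for a drop it is comparable to $1$. If $m$ is a positive function, $C^\infty_m$ is the space of functions on $\Omega$ such that $|\nabla^jf|\leq C_jm\rho^{-j}$ for all $j$. The initial velocity is a divergence-free field with
\begin{equation}\label{eq:v0}
|\nabla^jv_0|\leq C_j\kappa^j\quad\text{in }\Omega,\qquad j\geq0.
\end{equation}
For a drop, or for an irrotational (hence harmonic) field in an ocean, this only says that $v_0$ and its derivatives are bounded. The initial pressure $p_0$ is the solution of $-\Delta p_0=\tr(\nabla v_0)^2$ with the boundary conditions above, and $a_0=-\nabla_Np_0$.

We call a solution \emph{regular} on $[0,T]$ if its flow $\eta(t,\cdot):\Omega\to\Omega_t$ is bi-Lipschitz, if $p(t,\cdot)$ is continuous on $\overline{\Omega_t}$, and if
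\[\partial_t^2\eta+ge_n\in C([0,T];C^\infty_{\kappa\rho}).\]
Such a solution has a Lipschitz velocity and is smooth up to the surface away from the crests.

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^n$ be an acute drop or ocean, and let $v_0$ be a divergence-free field satisfying~\eqref{eq:v0}. Assume that for some $c>0$ one of the following holds:
\begin{itemize}
\item[(a)] $\tr(\nabla v_0)^2\geq c|\nabla v_0|^2$ in $\Omega$, and $v_0$ is not constant if $\Omega$ is a drop;
\item[(b)] $a_0\geq c\rho$ on $\cS$.
\end{itemize}
Then there is $T>0$ such that \eqref{E}, \eqref{BC} have a unique regular solution on $[0,T]$ with data $(\Omega,v_0)$. On the smooth part of the surface, $a>0$ and $|\Dt a|\leq Ca$. In case~(a), if $\nabla v_0$ vanishes at $y^*\in\cL$, then $D\eta(t,y)\to I$ as $y\to y^*$.
\end{thm}

Let us comment on this statement. First, the inequality in~(a) holds with $c=1$ for every irrotational field. Nothing is then required of $v_0$ at the crests, and no rate of vanishing of $a_0$ is prescribed. (A drop with constant velocity simply falls as a rigid body.) Condition~(b) allows the rotation to dominate the strain in part of the fluid.

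Second, the two regimes known in the plane are obtained together, and may occur on the same edge. The points of $\cL$ are in free fall, and $D\eta=I+tDv_0+O(t^2)$. A crest therefore opens or closes in general, as in~\cite{CEG2}. Where $\nabla v_0$ vanishes, for instance in an ocean released from rest, its tangent cone is unchanged, as in~\cite{Ag20}.

Third, the condition on the angles cannot be improved, except possibly at the endpoint. Suppose that an edge has an angle larger than $\pi/2$, or that the eigenvalue in~(ii) is smaller than $2n$. Then $\Omega$ contains a slightly narrower truncated cone with vertex $x^*$, carrying a positive harmonic function which vanishes on its sides and is homogeneous of degree less than $2$. Under~(a), $p_0$ is positive and superharmonic, so it dominates a multiple of this function. A regular solution has $|p_0|\leq C|x-x^*|^2$, hence none exists.

Finally, Theorem~\ref{thm:main} follows from the more general Theorem~\ref{thm:gen}, which also allows cusps. We work with data that are smooth away from the crests, whereas the planar results quoted above hold at finite regularity. We do not discuss the dependence on the data.

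Section~\ref{sec:geom} contains the algebraic identities and the strategy. Section~\ref{sec:analysis} sets up the function spaces and the elliptic theory. Section~\ref{sec:pressure} is devoted to the pressure and the Taylor coefficient, and Section~\ref{sec:energy} to the energy estimate for the linearized equation. The solution is constructed in Section~\ref{sec:constr}.

Our starting point is de Poyferr\'e's work on the beach problem (\cite{dP}), where the edge is the contact line with the bottom and $a$ does not degenerate. We take from it two ideas, which make sense in any dimension. One is to restrict the angle so that the first singular exponent of the edge lies beyond the order that the equations need. The other is to reach the Taylor coefficient by differentiating the elliptic problem for the pressure in time, since $\Dt$, unlike the translations, respects the edge and the boundary condition. In the plane, the importance of $\Dt a/a$ is already clear from~\cite{KW}. The main new ingredient is Proposition~\ref{prop:weights}, which leads under~(a) to the pointwise bound $|\Dt p|\leq Cp_0$. All the other estimates are then carried out in balls of radius $\rho$, where the domain is smooth.

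The remaining tools are borrowed. Uniformly local spaces were used for water waves by Alazard, Burq and Zuily (\cite{ABZ}), and scale-invariant spaces for the Euler equations by Elgindi and Jeong (\cite{EJ}). We linearize with Alinhac's good unknowns (\cite{Alinhac}), and arrive at a first order system close to that of~\cite{IPTT}. As in~\cite{Lindblad,Lannes}, existence comes from a Nash--Moser scheme. We use the simple one of Saint Raymond (\cite{SR}), with a quadratic error in the sense of Hamilton (\cite{Hamilton}).

\section{Geometry of the problem}\label{sec:geom}

The identities of this section hold pointwise in $\Omega\cup\cS$. The behavior of the solutions of the Dirichlet problems, at $\cL$ and at infinity, will be specified later.

\subsection{Lagrangian formulation}

From now on, all functions are functions of $t$ and of the label $y\in\Omega$. Thus $v=\partial_t\eta$, the material derivative is $\partial_t$, and we write $q=p\circ\eta$. With $A=(D\eta)^{-T}$, the symbols $\nabla=A\nabla_y$, $\dive$, $\curl$ and $\Delta$ denote the Eulerian operators. For functions attached to the initial time they agree with the flat ones. The $\nabla_i$ commute with each other, and
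\begin{equation}\label{eq:com}
[\partial_t,\nabla_i]=-(\nabla_iv_j)\nabla_j.
\end{equation}
Following~\cite{dP}, we work with the pressure gradient, or equivalently with $u=\partial_tv+ge_n$. It determines the flow by
\begin{equation}\label{eq:eta}
\eta(t,y)=y+tv_0(y)-\tfrac12gt^2e_n+\int_0^t(t-t')u(t',y)\dd t'.
\end{equation}
By~\eqref{eq:com}, $\partial_t\dive v=\dive u-\tr(\nabla v)^2$. Since $\dive v_0=0$, the Euler equations are equivalent to
\begin{equation}\label{eq:Phi}
\Phi(u):=u+\nabla q=0,
\end{equation}
where
\begin{equation}\label{eq:q}
-\Delta q=\tr(\nabla v)^2\text{ in }\Omega,\qquad q=0\text{ on }\cS.
\end{equation}
Let $N$ be the normal to the initial surface, and put $\sn=AN$ and $\fa=-N\cdot\nabla_yq$. On $\cS$ we have $\nabla q=-\fa\sn$ and $a=\fa|\sn|$.

\subsection{The linearized equation}

We regard $\eta$ and $q$ as functions of $u$, through~\eqref{eq:eta} and~\eqref{eq:q}, and we do not assume $\Phi(u)=0$. A variation $\dot u$ of $u$ induces the variation $w=\int_0^t(t-t')\dot u\dd t'$ of $\eta$, and a variation $\dot q$ of $q$. Put
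\begin{equation}\label{eq:good}
W=\partial_tw-w\cdot\nabla v,\qquad Q=\dot q-w\cdot\nabla q,\qquad s=w\cdot\sn\ \text{ on }\cS.
\end{equation}
By the analogue of~\eqref{eq:com}, the derivation $F\mapsto\dot F-w\cdot\nabla F$ commutes with $\nabla$. Applying it to~\eqref{eq:q}, and using $\partial_t\sn_i=-(\nabla_iv_j)\sn_j$, we get
\begin{equation}\label{eq:linQ}
-\Delta Q=2\tr(\nabla v\nabla W)\text{ in }\Omega,\qquad Q=\fa s\ \text{ and }\ \partial_ts=W\cdot\sn\ \text{ on }\cS.
\end{equation}
In the same way $\Phi'(u)\dot u=\partial_t^2w+\nabla Q+w\cdot\nabla\nabla q$, while~\eqref{eq:com} gives
\begin{equation}\label{eq:wtt}
\dot u=\partial_t^2w=\partial_tW+W\cdot\nabla v+w\cdot\nabla u.
\end{equation}
Hence
\begin{equation}\label{eq:lin}
\Phi'(u)\dot u=\partial_tW+W\cdot\nabla v+\nabla Q+w\cdot\nabla\Phi(u).
\end{equation}

\paragraph{The Taylor coefficient.}
The natural energy for this system is $\int_\Omega|W|^2+\int_\cS\fa s^2$. To propagate it we need $|\partial_t\fa|\lesssim\fa$, although $\fa$ vanishes on $\cL$ at a rate which depends on the data and may vary along an edge. Differentiating~\eqref{eq:q} in time, we find that $\partial_tq$ vanishes on $\cS$ and that
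\begin{equation}\label{eq:qt}
-\Delta\partial_tq=2\tr(\nabla v\nabla u)-2\tr(\nabla v\nabla^2q)-2\tr(\nabla v)^3-\Delta v\cdot\nabla q.
\end{equation}
When $u=-\nabla q$, this is the equation for $\Dt p$ in~\cite[Section~4]{dP}. Suppose that $\nabla v$ has size $\sigma(y)$, that $q$ has size $\alpha(y)\rho^2$, and that each derivative costs $1/\rho$. If $\alpha\lesssim\sigma\lesssim1$, the right-hand side of~\eqref{eq:qt} is $O(\sigma^2)$. So $\partial_tq$ is no larger than $q$ as soon as the Green potential of $\sigma^2$ is $O(\alpha\rho^2)$. This motivates Definition~\ref{def:adm} below.

\section{Analysis on domains with crests}\label{sec:analysis}

Except in Subsection~\ref{sub:acute}, $\Omega$ is here any connected open set, $\cL$ is a closed subset of $\partial\Omega$, and $\cS=\partial\Omega\setminus\cL$ is not empty. We use freely the local theory of the Dirichlet problem in smooth domains (\cite{GT}) and the basic facts of potential theory (\cite{AG}). Constants in $\lesssim$ and $\approx$ may depend on the number of derivatives, but never on the point or on the chart.

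\subsection{Local coordinates}

\begin{defn}
A \emph{scale} on $\Omega$ is a function $\rho\geq0$ on $\overline\Omega$, vanishing exactly on $\cL$, with Lipschitz constant at most $1/100$, and with the following property. For $x\in\cS$, after a rotation, $(\Omega-x)/\rho(x)$ coincides in the ball of radius $20$ with $\{z_n>\varphi_x(z')\}$, where $|\nabla\varphi_x|\leq1/100$ and the derivatives of each order of $\varphi_x$ are bounded uniformly in $x$.

A \emph{weight} is a positive continuous function $m$ on $\Omega\cup\cS$ such that $m(y)\approx m(x)$ whenever $|x-y|\leq\rho(x)$.
\end{defn}

We fix a scale, and set
\[\delta(x)=\min\Big(1,\frac{\dist(x,\partial\Omega)}{\rho(x)}\Big),\qquad D_x=\Omega\cap B(x,\rho(x)),\qquad D_x^*=\Omega\cap B(x,3\rho(x)).\]
Each $D_x$ contains a ball of radius $\approx\rho(x)$ on which $\delta\approx1$.

At $x\in\cS$ we have, in the rotated frame, the boundary chart $z\mapsto x+\rho(x)(z',z_n+\varphi_x(z'))$. If $\delta(x)\geq\frac12$ we have the interior chart $z\mapsto x+\rho(x)z/10$. We write $B_r$ for $\{|z|<r,\ z_n\geq0\}$ in the first case and for $\{|z|<r\}$ in the second. Taking the centers in maximal $\rho/100$-separated subsets of $\cS$ and of $\{\delta\geq\frac12\}$, we get charts $\Theta_i$ such that the $\Theta_i(B_1)$ cover $\Omega\cup\cS$, each $\Theta_i(B_4)$ meets a bounded number of the others, and the transition maps are bounded in $C^\infty$. We choose $\chi_i$ supported in $\Theta_i(B_2)$, with $\chi_i\circ\Theta_i$ bounded in $C^\infty$ and $\sum\chi_i^2=1$.

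For a weight $m$ and an integer $k\geq0$, let $m_i=m(\Theta_i(0))$, and let $H^k_m$ be the Banach space with norm
\[\|f\|_{k,m}=\sup_i\,m_i^{-1}\|f\circ\Theta_i\|_{H^k(B_1)}.\]
Replacing $B_1$ by $B_3$ gives an equivalent norm, and $H^\infty_m:=\bigcap_kH^k_m=C^\infty_m$. The spaces $H^k_m(\cS)$ are defined in the same way, with the same notation for the norm. The gradient maps $H^{k+1}_m$ to $H^k_{m/\rho}$, and the trace maps it to $H^k_m(\cS)$. The formula $\cE h=\sum_i\chi_i(z)\,(\chi_ih)(z')$, summed over boundary charts, defines an extension operator from $H^k_m(\cS)$ to $H^k_m$.

We fix once and for all
\[k_0=n+1,\qquad k_1=k_0+3,\qquad d=k_1+1,\]
so that $H^{k_0}\subset C^1$ in each chart. For $k\geq k_0$, Moser's inequalities give
\begin{equation}\label{eq:prod}
\|ff'\|_{k,mm'}\lesssim\|f\|_{k,m}\|f'\|_{k_0,m'}+\|f\|_{k_0,m}\|f'\|_{k,m'},
\end{equation}
and, in a chart, for $Z=\chi\partial^\gamma$ with $\chi$ a cutoff, $|\gamma|\leq k$ and $j\in\{0,1\}$,
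\begin{equation}\label{eq:moser}
\|[Z,f]f'\|_{H^j}\lesssim\|f\|_{H^{k_0}}\|f'\|_{H^{k+j-1}}+\|f\|_{H^{k+j}}\|f'\|_{H^{k_0}}.
\end{equation}
The interpolation inequalities also pass from the charts to $H^k_m$. Finally, extend $(\chi_if)\circ\Theta_i$ to $\R^n$ by Stein's operator, remove the frequencies larger than $\theta\geq1$, multiply by $\chi_i$ and sum over $i$. This defines smoothing operators with
\begin{equation}\label{eq:smooth}
\|S_\theta f\|_{k+j,m}\lesssim\theta^j\|f\|_{k,m},\qquad\|f-S_\theta f\|_{k,m}\lesssim\theta^{-j}\|f\|_{k+j,m},\qquad j\geq0.
\end{equation}

\subsection{Superharmonic functions}

Let $G$ be the Green operator of $-\Delta_y$ in $\Omega$, with kernel $G(x,y)$. For $f\geq0$, $Gf$ is the increasing limit of the solutions of the Dirichlet problems in smooth bounded domains exhausting $\Omega$. In particular it lies below every nonnegative supersolution.

\begin{lem}\label{lem:harnack}
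If $U\geq0$ is superharmonic in $\Omega$ and $x\in\Omega\cup\cS$, then
\[\rho(x)^{-n}\int_{D_x^*}U\lesssim\inf_{D_x^*}\frac U\delta.\]
Moreover $Gm\gtrsim m\rho^2\delta$ for every weight $m$.
\end{lem}

\begin{proof}
Rescale so that $\rho(x)=1$. There is a smooth connected domain $D$, in a family with uniform bounds, such that $\Omega\cap B(x,4)\subset D\subset\Omega$. Indeed, if $\dist(x,\partial\Omega)\geq5$ we take $B(x,4)$. Otherwise we take the image, by the boundary chart at the nearest point of $\cS$, of a fixed smooth domain lying between the half-balls of radii $12$ and $15$.

Let $d_D$ be the distance to $\partial D$ and $G_D$ the Green operator of $D$. Then
\[G_D1\lesssim d_D,\qquad G_D(y,y')\gtrsim d_D(y)d_D(y').\]
The first bound comes from the exterior ball barrier. The second is the quantitative Hopf lemma (\cite[Lemma~3.2]{BC}). Its proof uses only the mean value inequality and the interior ball barrier, so the constant is uniform in our family. If $U=G_D\mu$ with $\mu\geq0$, then
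\[U(y)\gtrsim d_D(y)\int d_D\dd\mu\gtrsim d_D(y)\int G_D1\dd\mu=d_D(y)\int_DU.\]
A general $U$ is the increasing limit of the potentials $\min(U,jG_D1)$, so it satisfies the same inequality. Since $d_D\gtrsim\delta$ on $D_x^*$, the first claim follows. The second follows from $G\geq G_D$.
\end{proof}

\subsection{Elliptic regularity}

\begin{defn}\label{def:adm}
A pair of weights $(\sigma,\alpha)$ is \emph{admissible} if
\[\sigma^2\lesssim\alpha\lesssim\sigma\qquad\text{and}\qquad G[\sigma^2]\lesssim\alpha\rho^2.\]
\end{defn}

Both weights are then bounded. Given a map $\eta$ on $\Omega$, we write $\Xi=D\eta-I$ and
\[P=\Delta-\Delta_y=(A^TA-I):\nabla_y^2+A_{ij}(\partial_jA_{il})\partial_l.\]

\begin{prop}\label{prop:ell}
Let $(\sigma,\alpha)$ be admissible and $\psi=G[\sigma^2]$. There is $\eps_0>0$ such that the following holds if $\Xi\in H^\infty_\sigma$ and $\|\Xi\|_{k_0+1,\sigma}\leq\eps_0$. For $k\geq k_0$, $f\in H^k_{\sigma^2}$ and $h\in H^{k+2}_{\sigma^2\rho^2}(\cS)$, there is a unique $Q\in C^2(\Omega)$ with
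\[-\Delta Q=f,\qquad Q-\cE h=O(\psi).\]
It equals $h$ on $\cS$. With $\Gamma=\|f\|_{k_0,\sigma^2}+\|h\|_{k_0+2,\sigma^2\rho^2}$, we have $|Q-\cE h|\lesssim\Gamma\psi$ and
\begin{equation}\label{eq:ell}
\|Q\|_{k+2,\alpha\rho^2}\lesssim\|f\|_{k,\alpha}+\|h\|_{k+2,\alpha\rho^2}+(1+\|\Xi\|_{k+1,\sigma})\Gamma.
\end{equation}
The solution is unchanged if $\cE h$ is replaced by another extension of $h$ in $H^{k+2}_{\sigma^2\rho^2}$. The operator $I-PG$ is invertible on $H^k_{\sigma^2}$, with a bound in terms of $\|\Xi\|_{k+1,\sigma}$, and $Q=G(I-PG)^{-1}f$ when $h=0$.
\end{prop}

Only a fixed number of derivatives of the data are measured with the smaller weight $\sigma^2$ in~\eqref{eq:ell}. This will be needed in Section~\ref{sec:energy}.

\begin{proof}
We begin with the flat Laplacian. The solutions in the exhausting domains which converge to $\psi$ are $O(\alpha\rho^2)$, and their Laplacians are $O(\alpha)$. The exterior ball barrier at points of $\cS$ therefore gives $\psi\lesssim\alpha\rho^2\delta$. If $F\in H^k_{\sigma^2}$, then $|GF|\lesssim\|F\|_{k_0,\sigma^2}\psi$. So $GF$ vanishes on $\cS$, and local regularity in each chart shows that $G$ is bounded from $H^k_{\sigma^2}$ to $H^{k+2}_{\alpha\rho^2}$. Also, a harmonic function which is $O(\psi)$ vanishes, because the greatest harmonic minorant of a potential is zero.

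For $\eps_0$ small we have $|\Xi|\leq\frac12$ and $\|A-I\|_{k+1,\sigma}\lesssim\|\Xi\|_{k+1,\sigma}$. Hence $P$ maps $H^{k+2}_{\alpha\rho^2}$ to $H^k_{\sigma\alpha}\subset H^k_{\sigma^2}$, with norm $\lesssim\|\Xi\|_{k+1,\sigma}$. We choose $\eps_0$ so that $PG$ has norm at most $\frac12$ on $H^{k_0}_{\sigma^2}$. Then
\[Q=\cE h+G(I-PG)^{-1}(f+\Delta\cE h)\]
is a solution, with $|Q-\cE h|\lesssim\Gamma\psi$ and $\|Q\|_{k_0+2,\alpha\rho^2}\lesssim\Gamma$.

Suppose $\Delta Q=0$ and $Q=O(\psi)$. Then $Q$ vanishes on $\cS$, and $Q\in H^{k_0+2}_{\alpha\rho^2}$ by local regularity. So $F=-\Delta_yQ=PQ$ lies in $H^{k_0}_{\sigma^2}$. The function $Q-GF$ is harmonic and $O(\psi)$, hence zero. Thus $F=PGF$, so $F=0$ and $Q=0$. This proves uniqueness. Two extensions of $h$ differ by $O(\sigma^2\rho^2\delta)$, which is $O(\psi)$ by Lemma~\ref{lem:harnack}.

For $k>k_0$, the solution is locally in $H^{k+2}$. In each chart we apply the $H^2$ estimate to $\chi\partial^\gamma Q$, where $|\gamma|\leq k$ and the derivatives are tangential in a boundary chart. We bound the commutators by~\eqref{eq:moser}, and recover the normal derivatives from the equation. This gives
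\[\|Q\|_{k+2,\alpha\rho^2}\lesssim\|f\|_{k,\alpha}+\|h\|_{k+2,\alpha\rho^2}+\|Q\|_{k+1,\alpha\rho^2}+\|\Xi\|_{k+1,\sigma}\|Q\|_{k_0+2,\alpha\rho^2},\]
and~\eqref{eq:ell} follows by induction. Finally, when $h=0$ we have $(I-PG)^{-1}f=f+PQ$, which is bounded in $H^k_{\sigma^2}$ by~\eqref{eq:ell}.
\end{proof}

\subsection{Acute domains}\label{sub:acute}

Let $\Omega$ be an acute drop or ocean, with $\kappa$ and $\rho$ as in the introduction. Near a point of type~(i), the distance from a point of one face to the other faces is comparable to its distance to $\cL$. Near a point of type~(ii), the model is invariant by dilations. Since $\partial\Omega$ is compact, up to periods or to a flat part, $\rho$ is a scale if $c_0$ is small, and $\kappa$ is a weight. For the same reasons $\Omega$ satisfies an exterior cone condition, and is \emph{quasiconvex}: any two points $x,y$ are joined in $\Omega$ by a path of length $\lesssim|x-y|$.

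For a drop we put $\fh=0$. For an ocean, let $\fh$ be the harmonic function which vanishes on $\partial\Omega$ and is such that $\fh+x_n$ is bounded. By the maximum principle, $\fh\geq0$ and $|\fh+x_n|\leq\ell$. In both cases we put
\[\Psi=\fh+G[\kappa^2].\]
The next lemma is the only place where the angles are used.

\begin{lem}\label{lem:barrier}
There are $r>0$ and, for each $x^*\in\cL$, a function $b$ on $\Omega\cap B(x^*,r)$ such that, uniformly in $x^*$,
\[b\approx|x-x^*|^2,\qquad|\nabla b|\lesssim|x-x^*|,\qquad-\Delta b\gtrsim1.\]
Moreover $\Psi\lesssim\kappa\rho^2\delta$. In particular $(\kappa,\kappa)$ is admissible.
\end{lem}

\begin{proof}
If $f_i(x^*)=f_j(x^*)=0$ with $i\neq j$, take $b=f_if_j+\lambda|x-x^*|^2$. Then
\[-\Delta b=-2\nabla f_i\cdot\nabla f_j-2n\lambda+O(|x-x^*|),\]
which is bounded below by a positive constant for $\lambda$ and $r$ small. At a conical point with section $\omega$, solve $-\Delta_\omega\phi-2n\phi=1$ with $\phi=1$ on $\partial\omega$. Since $2n$ is below the first eigenvalue, $\phi\geq1$. The function $|x|^2\phi(x/|x|)$ has Laplacian $-1$, and transporting it by the diffeomorphism changes its Laplacian by $O(|x-x^*|)$. The constants are uniform because $\cL$ is compact up to periods.

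Since $-\Delta\log(1/\kappa)=\kappa^2$, we have
\begin{equation}\label{eq:log}
G[\kappa^2]\leq\log(1/\kappa),
\end{equation}
and so $\Psi\lesssim1/\kappa$. This gives $\Psi\lesssim\kappa\rho^2$ where $\dist(x,\cL)\geq r$. By the exterior cone condition, $\Psi$ is continuous on $\overline\Omega$ and vanishes on $\partial\Omega$. The maximum principle in $\Omega\cap B(x^*,r)$ then gives $\Psi\lesssim b$. Choosing $x^*$ closest to $x$, we get $\Psi\lesssim\kappa\rho^2$ everywhere. The exterior ball barrier supplies the factor $\delta$.
\end{proof}

\section{The pressure}\label{sec:pressure}

The assumption under which we solve the equations is that, for some admissible pair $(\sigma,\alpha)$,
\begin{equation*}\tag{T}\label{T}
\left\{\begin{aligned}
&\dive v_0=0,\qquad-\Delta p_0=\tr(\nabla v_0)^2,\qquad p_0|_\cS=0,\\
&\nabla v_0\in H^\infty_\sigma,\qquad p_0\in H^\infty_{\alpha\rho^2},\qquad a_0\gtrsim\alpha\rho\ \text{ on }\cS.
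\end{aligned}\right.
\end{equation*}

\subsection{The initial pressure}

\begin{prop}\label{prop:weights}
Under the assumptions of Theorem~\ref{thm:main}, there is an admissible pair $(\sigma,\alpha)$ with $\sigma\lesssim\kappa$ for which~\eqref{T} holds. In case~(a), $G[\sigma^2]\lesssim p_0$, and $\alpha(y)\to0$ when $y$ tends to a point of $\cL$ where $\nabla v_0$ vanishes.
\end{prop}

\begin{proof}
We have $p_0=g\fh+G[\tr(\nabla v_0)^2]$, so that $|p_0|\leq C_0\Psi\lesssim\kappa\rho^2$ for some $C_0$. In case~(b), local regularity shows that $\sigma=\alpha=\kappa$ is suitable.

In case~(a), $p_0$ is positive and superharmonic. We read the weights off the data:
\[\alpha(x)=\rho(x)^{-n-2}\int_{D_x}p_0,\qquad\sigma_0(x)^2=\rho(x)^{-n}\int_{D_x}|\nabla v_0|^2\delta,\qquad\sigma=\sigma_0+\alpha.\]
Clearly $\alpha\leq\sigma\lesssim\kappa$.

\paragraph{The weight $\alpha$.}
If $|x-y|\leq\rho(x)$, then $D_y\subset D_x^*$, and Lemma~\ref{lem:harnack} gives
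\[\int_{D_y}p_0\leq\int_{D_x^*}p_0\lesssim\rho(x)^n\inf_{D_x^*}\frac{p_0}\delta\lesssim\int_{D_y}p_0.\]
Therefore $\alpha$ is a weight, and
\begin{equation}\label{eq:lower}
p_0\gtrsim\alpha\rho^2\delta.
\end{equation}
We claim that for some integer $L\geq1$,
\begin{equation}\label{eq:poly}
\alpha\gtrsim\kappa(\kappa\rho)^L.
\end{equation}
Call a step a move from $x$ to a point of $D_x$. It changes $\alpha$ by a bounded factor. Outside any fixed neighborhood $\{\dist(x,\cL)<r'\}$ we have $\alpha\gtrsim\kappa$. For a drop this follows from compactness. For an ocean it holds in $\{x_n\leq-\ell-1\}$ because $p_0\geq g\fh$, and this region is reached from the other points in a bounded number of steps. Now let $x$ be close to $\cL$. We move along a fixed direction pointing into the corner in case~(i), and along a ray of the cone in case~(ii). After a length $\lambda$, the distance to $\cL$ is $\approx\dist(x,\cL)+\lambda$. So we leave a fixed neighborhood of $\cL$ in $O(|\log\rho(x)|)$ steps, and~\eqref{eq:poly} follows.

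\paragraph{The weight $\sigma$.}
Let $\Pi$ be the Taylor polynomial of $\nabla v_0$ at $x$, of degree $L-1$. By~\eqref{eq:v0} and~\eqref{eq:poly}, for every $j$,
\[\rho^j|\nabla^j(\nabla v_0-\Pi)|\lesssim\kappa(\kappa\rho)^L\lesssim\alpha(x)\quad\text{on }D_x^*.\]
All norms on polynomials of degree less than $L$ are equivalent, and $D_x$ contains a ball of radius $\approx\rho(x)$ where $\delta\approx1$. Hence
\[\sup_{D_x^*}\rho^j|\nabla^{j+1}v_0|\lesssim\sigma_0(x)+\alpha(x)=\sigma(x).\]
For $j=0$ this gives $\sigma_0(y)\lesssim\sigma(x)$ when $|x-y|\leq\frac32\rho(x)$, so $\sigma$ is a weight. For general $j$ it says that $\nabla v_0\in H^\infty_\sigma$.

\paragraph{The potential of $\sigma_0^2$.}
If $y\in D_x$ then $x\in D_y^*$. By Fubini's theorem, and Lemma~\ref{lem:harnack} applied to $G(x',\cdot)$,
\begin{align*}
G[\sigma_0^2](x')&\lesssim\int_\Omega|\nabla v_0(y)|^2\,\delta(y)\rho(y)^{-n}\int_{D_y^*}G(x',x)\dd x\dd y\\
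&\lesssim\int_\Omega G(x',y)|\nabla v_0(y)|^2\dd y\lesssim p_0(x').
\end{align*}
The last inequality uses~(a).

\paragraph{The potential of $\alpha^2$.}
We build a supersolution as a concave homogeneous function of two supersolutions, a device familiar from the theory of Hardy inequalities (see~\cite{DFP}). Let $\zeta=p_0/(C_0\Psi)\in(0,1]$ and $U=C_0\Psi(\zeta-\frac12\zeta^2)$. Then $0\leq U\leq p_0$, and
\[-\Delta U=(1-\zeta)(-\Delta p_0)+\tfrac12C_0\zeta^2(-\Delta\Psi)+C_0\Psi|\nabla\zeta|^2\geq\tfrac12C_0\zeta^2\kappa^2.\]
By~\eqref{eq:lower} and Lemma~\ref{lem:barrier}, $\zeta\gtrsim\alpha/\kappa$. So $-\Delta U\gtrsim\alpha^2$, and $G[\alpha^2]\lesssim U\leq p_0$.

\paragraph{Conclusion.}
With Lemma~\ref{lem:harnack}, we have shown that $\sigma^2\rho^2\delta\lesssim G[\sigma^2]\lesssim p_0$. Integrating over $D_x$ gives $\sigma^2\lesssim\alpha$. Now $p_0$ vanishes on $\cS$, its average over each chart is $O(\alpha\rho^2)$, and $\Delta p_0\in H^\infty_{\sigma^2}\subset H^\infty_\alpha$. By local regularity, $p_0\in H^\infty_{\alpha\rho^2}$. In particular $G[\sigma^2]\lesssim\alpha\rho^2$, so the pair is admissible. The bound $a_0\gtrsim\alpha\rho$ follows from~\eqref{eq:lower}.

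Finally, let $\nabla v_0$ vanish at $y^*\in\cL$. For $\lambda>0$ small, the barriers of Lemma~\ref{lem:barrier} satisfy
\[-\Delta b^{1+\lambda}=(1+\lambda)b^\lambda\big(-\Delta b-\lambda|\nabla b|^2/b\big)\geq0.\]
Let $r'\leq r$ and $x^*\in\cL\cap B(y^*,r')$. In $\Omega\cap B(x^*,r')$ we have $-\Delta p_0\lesssim r'^2$, so the maximum principle gives $p_0\leq Cr'^2b+C_{r'}b^{1+\lambda}$ there. Taking $x^*$ closest to $y$, we find $\limsup_{y\to y^*}\alpha(y)\lesssim r'^2$, and $r'$ is arbitrary.
\end{proof}

\subsection{Differentiation in time}\label{sub:time}

From here until the proof of Theorem~\ref{thm:main}, $\Omega$ is any domain with a scale, and we assume~\eqref{T}. To prove uniqueness in a class which does not depend on the data, we also fix an admissible pair $(\sigma',\alpha')$ with $\sigma\lesssim\sigma'$ and $\alpha\lesssim\alpha'$. Multiplying $\alpha'$ by a constant, we may assume $2\alpha\leq\alpha'$. The letters $(\tau,\beta)$ will stand for either $(\sigma,\alpha)$ or $(\sigma',\alpha')$. We put
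\[X_\beta=C([0,T];H^\infty_{\beta\rho}),\qquad|u|_{k,\beta}=\sup_{[0,T]}\|u(t)\|_{k,\beta\rho},\qquad\cB_\beta=\{u\in X_\beta:\ |u+\nabla_yp_0|_{3d,\beta}\leq1\}.\]
All constants below are independent of $T\leq T_0$.

\begin{prop}\label{prop:q}
There is $T_0\in(0,1]$ such that the following holds for $T\leq T_0$. For $u\in\cB_\beta$, problem~\eqref{eq:q} has a unique solution with $q(t)-p_0=O(G[\tau^2])$ for each $t$. It belongs to $C^1([0,T];H^\infty_{\beta\rho^2})$, satisfies $q(0)=p_0$ and $|\partial_tq|\lesssim G[\tau^2]$, and for $k\geq k_0$,
\begin{equation}\label{eq:tameq}
\|q\|_{k+3,\beta\rho^2}+\|\partial_tq\|_{k+2,\beta\rho^2}+|\Phi(u)|_{k,\beta}\lesssim1+|u|_{k+3,\beta}.
\end{equation}
If $\dot u\in X_\beta$, then $\dot q=O(G[\tau^2])$ and $|\Phi'(u)\dot u|_{2d,\beta}\lesssim|\dot u|_{3d,\beta}$. If also $u+\dot u\in\cB_\beta$, then
\begin{equation}\label{eq:taylor}
|\Phi(u+\dot u)-\Phi(u)-\Phi'(u)\dot u|_{2d,\beta}\lesssim|\dot u|_{3d,\beta}^2.
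\end{equation}
Finally, for $u\in\cB_\alpha$,
\begin{equation}\label{eq:at}
\fa\approx\alpha\rho,\qquad|\partial_t\fa|\lesssim\fa\qquad\text{on }[0,T]\times\cS.
\end{equation}
\end{prop}

By uniqueness, the two choices of $(\tau,\beta)$ give the same $q$ on $\cB_\alpha\subset\cB_{\alpha'}$.

\begin{proof}
By~\eqref{eq:eta}, and since $\beta\lesssim\tau$,
\[T^{-1}\|\Xi\|_{k+2,\tau}+\|\partial_t\Xi\|_{k+2,\tau}\lesssim1+|u|_{k+3,\beta}.\]
So Proposition~\ref{prop:ell} applies if $T_0$ is small. It gives
\begin{equation}\label{eq:formq}
q-p_0=G(I-PG)^{-1}F,\qquad F=\tr(\nabla v)^2-\tr(\nabla_yv_0)^2+Pp_0\in H^\infty_{\tau^2}.
\end{equation}
Together with~\eqref{eq:ell} and~\eqref{eq:prod}, this proves the bounds on $q$ and $\Phi(u)$. Also $F(0)=0$.

The function $F$ and the coefficients of $P$ are polynomials in $A$, $\nabla_yA$ and $\partial_t\Xi$. Hence $F\in H^k_{\tau^2}$, and $PG$ as an operator on $H^k_{\tau^2}$, depend smoothly on $(\Xi,\partial_t\Xi)\in(H^{k+1}_\tau)^2$. The same is then true of $(I-PG)^{-1}F\in H^k_{\tau^2}$. By Proposition~\ref{prop:ell}, its differentials are bounded in terms of $\|(\Xi,\partial_t\Xi)\|_{k+1,\tau}$. Since $(\Xi,\partial_t\Xi)$ is affine in $u$ and $\cB_\beta$ is convex, the statements on $\dot q$ and $\Phi'(u)$, and~\eqref{eq:taylor}, follow.

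Since $(\Xi,\partial_t\Xi)$ is $C^1$ in time, the same argument shows that $q$ is $C^1$ and that $\partial_tq=O(G[\tau^2])$. Therefore $\partial_tq$ is the solution of~\eqref{eq:qt} given by Proposition~\ref{prop:ell}. The terms on the right of~\eqref{eq:qt} carry the weights $\tau\beta$ or $\tau^3$, so their norms in $H^k_{\tau^2}$ are $\lesssim1+|u|_{k+3,\beta}$. This proves the bounds on $\partial_tq$. For $\beta=\alpha$ they give $|\partial_t\fa|\lesssim\alpha\rho$. As $\fa(0)=a_0\approx\alpha\rho$, we obtain~\eqref{eq:at} after decreasing $T_0$.
\end{proof}

\section{The energy}\label{sec:energy}

We now invert the linearized operator, up to the last term of~\eqref{eq:lin}, which vanishes on solutions.

\begin{prop}\label{prop:lin}
Let $T\leq T_0$, $u\in\cB_\alpha$ and $f\in X_\beta$. There is a unique $\dot u\in X_\beta$ such that
\begin{equation}\label{eq:approx}
\Phi'(u)\dot u=f+w\cdot\nabla\Phi(u),\qquad w=\int_0^t(t-t')\dot u\dd t'.
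\end{equation}
For $k\geq d$, it satisfies
\begin{equation}\label{eq:tame}
|\dot u|_{k,\beta}\lesssim|f|_{k+d,\beta}+(1+|u|_{k+d,\alpha})|f|_{d,\beta}.
\end{equation}
\end{prop}

\begin{proof}
Let $\Lambda_\eps$ be the convolution in $z'$ with an even mollifier at scale $\eps\leq1$. On $\cS$, put $J_\eps=\sum_i\chi_i\Lambda_\eps\chi_i$, where each term is computed in its own chart, and $J_0=I$. For $0\leq\eps\leq1$ we consider
\begin{equation}\label{eq:sys}
\left\{\begin{aligned}
&\partial_tW+W\cdot\nabla v+\nabla Q=f,&&-\Delta Q=2\tr(\nabla v\nabla W)&&\text{in }\Omega,\\
&\partial_ts=J_\eps(W\cdot\sn),&&Q=\fa J_\eps s&&\text{on }\cS,
\end{aligned}\right.
\end{equation}
with $W(0)=0$ and $s(0)=0$. The unknowns $W$ and $s$ are $C^1$ in time, with values in $H^\infty_{\beta\rho}$ and $H^\infty_{\beta\rho}(\cS)$. The function $Q$ is defined by Proposition~\ref{prop:ell} for the pair $(\tau,\beta)$. This is legitimate, because its data carry the weights $\sigma\beta\lesssim\tau^2$ and $\alpha\beta\rho^2\lesssim\tau^2\rho^2$.

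For $k\geq k_1$, let $M_k=1+|u|_{k+3,\alpha}$ and
\begin{align*}
E_k&=\|W\|_{k,\beta\rho}+\|\dive W\|_{k,\beta}+\|s\|_{k-1,\beta\rho}+\|s\|_{k,\beta\rho/\sqrt\alpha},\\
R_k&=E_k+|f|_{k+1,\beta}+M_k\big(E_{k_1}+|f|_{k_1+1,\beta}\big).
\end{align*}
The quantity $M_k$ bounds $A-I$ and $\nabla v$ in $H^{k+2}_\sigma$, and $\fa$ in $H^{k+1}_{\alpha\rho}(\cS)$. Since $M_{k_1}\lesssim1$, we have $M_kR_{k_1}\lesssim R_k$. We shall prove that, uniformly in $\eps$,
\begin{equation}\label{eq:energy}
E_k(t)^2\lesssim\int_0^tR_k(t')^2\dd t'.
\end{equation}

\paragraph{The linearized pressure.}
The $J_\eps$ are uniformly bounded on every $H^k_m(\cS)$. Since $\sqrt\alpha\lesssim1$, the last term of $E_k$ gives $\|\fa J_\eps s\|_{k,\beta\rho^2}\lesssim R_k$. The third term of $E_{k_1}$ gives $\|\fa J_\eps s\|_{k_0+2,\tau^2\rho^2}\lesssim E_{k_1}$. By~\eqref{eq:ell}, with $k-2$ in place of $k$,
\begin{equation}\label{eq:Q}
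\|Q\|_{k,\beta\rho^2}\lesssim R_k.
\end{equation}

\paragraph{Divergence and curl.}
From~\eqref{eq:com} and~\eqref{eq:sys},
\begin{align*}
\partial_t\dive W&=\dive f-W\cdot\nabla\dive v,\\
\partial_t\curl W&=\curl f+\nabla v*\nabla W+W*\nabla^2v,
\end{align*}
where $*$ denotes bilinear expressions with constant coefficients. No derivative of $W$ appears on the right of the first line. Integrating these identities and~\eqref{eq:sys} in time, and using~\eqref{eq:prod}, \eqref{eq:Q} and the trace theorem, we get
\begin{equation}\label{eq:low}
\|\dive W\|_{k,\beta}+\|\curl W\|_{k-1,\beta}+\|W\|_{k-1,\beta\rho}+\|s\|_{k-1,\beta\rho}\lesssim\int_0^tR_k.
\end{equation}

\paragraph{Commutators.}
Fix a boundary chart $\Theta_i$. In this paragraph and the next two, we write $W$, $s$, $f$, $Q$, $v$, $\fa$, $\nabla$ for
\[\frac W{\beta_i\rho_i},\quad\frac s{\beta_i\rho_i},\quad\frac f{\beta_i\rho_i},\quad\frac Q{\beta_i\rho_i^2},\quad\frac v{\rho_i},\quad\frac\fa{\rho_i},\quad\rho_i\nabla,\]
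expressed in the variable $z$. Time is not rescaled, and~\eqref{eq:sys} keeps its form. Now $\nabla=\tilde A\nabla_z$, with $\tilde A$ and its inverse bounded in $H^{k_0}$. By Proposition~\ref{prop:q}, $\fa\approx\alpha_i$ and $\|\fa\|_{H^{k_0}}+|\partial_t\fa|\lesssim\alpha_i$. Sobolev norms are taken over $B_3$, and over the neighboring charts when $J_\eps$ is involved.

Let $Z=\chi\partial_{z'}^\gamma$, where $|\gamma|\leq k$ and $\chi$ is a cutoff supported in $B_2$ and equal to $1$ on $B_1$. By~\eqref{eq:moser} and~\eqref{eq:Q},
\begin{equation}\label{eq:int}
\|\partial_tZW+\nabla ZQ\|_{L^2}+\|\dive ZW\|_{L^2}+\|ZQ\|_{L^2}\lesssim R_k.
\end{equation}
On the boundary we use Friedrichs' lemma: for $j\in\{0,1\}$, $[\Lambda_\eps,\phi]$ maps $H^{j-1}$ to $H^j$ with norm $\lesssim\|\phi\|_{C^1}$, uniformly in $\eps$. Only a bounded number of the terms of $J_\eps$ meet our chart. Applying the lemma to each of them in its own coordinates, where $\Lambda_\eps$ is symmetric, we get
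\begin{gather}
\|[Z,J_\eps]h\|_{H^j}\lesssim\|h\|_{H^{k+j-1}},\qquad j\in\{0,1\},\label{eq:F1}\\
\Big|\int\phi\,(h\,J_\eps h'-h'J_\eps h)\dd z'\Big|\lesssim\|\phi\|_{C^1}\|h\|_{L^2}\|h'\|_{H^{-1}},\label{eq:F2}
\end{gather}
the latter for $h,h'$ supported in $B_2\cap\{z_n=0\}$. Put $F=W\cdot\sn$. On $\{z_n=0\}$, the trace theorem and the definition of $E_k$ give
\begin{equation}\label{eq:bd1}
\|F\|_{H^{k-1}}+\|ZF\|_{H^{-1}}+\sqrt{\alpha_i}\,\|s\|_{H^k}+\|ZQ\|_{L^2}\lesssim R_k.
\end{equation}
By~\eqref{eq:moser} and~\eqref{eq:F1}, still on $\{z_n=0\}$,
\begin{equation}\label{eq:bd2}
\|ZW\cdot\sn-ZF\|_{L^2}+\|\partial_tZs-J_\eps ZF\|_{L^2}+\|ZQ-\fa J_\eps Zs\|_{H^1}\lesssim R_k.
\end{equation}

\paragraph{Evolution of the tangential energy.}
Let $\dd\mu=\rho_i^{-n}\det(D\eta)\dd y$ and $\dd\mu'=\rho_i^{1-n}\det(D\eta)\dd S$, where $\dd S$ is the area element of $\cS$. Their densities with respect to $\dd z$ and $\dd z'$ are $\approx1$, with bounded first derivatives in $(t,z)$. For a field $Y$ supported in $B_2$, Green's formula reads $\int\dive Y\dd\mu=\int Y\cdot\sn\dd\mu'$. Consider
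\[e=\frac12\int|ZW|^2\dd\mu+\frac12\int\fa|Zs|^2\dd\mu'.\]
By~\eqref{eq:at}, the term in which $\partial_t$ falls on $\fa$ is $O(e)$. Using~\eqref{eq:int} and Green's formula, and then~\eqref{eq:bd1} and~\eqref{eq:bd2}, we find
\begin{align*}
\frac{\dd e}{\dd t}&=\int\big(\fa\,Zs\,\partial_tZs-ZQ\;ZW\cdot\sn\big)\dd\mu'+O(R_k^2)\\
&=\int\fa\big(Zs\,J_\eps ZF-ZF\,J_\eps Zs\big)\dd\mu'+O(R_k^2).
\end{align*}
By~\eqref{eq:F2}, the last integral is $\lesssim\alpha_i\|Zs\|_{L^2}\|ZF\|_{H^{-1}}\lesssim R_k^2$. Hence $e(t)\lesssim\int_0^tR_k^2$. This controls $\sqrt{\alpha_i}\,s$ in $H^k$, and the tangential derivatives of $W$, on $B_1$. In an interior chart the same computation applies to all derivatives, with no boundary term.

\paragraph{Normal derivatives.}
Let $\xi=\tilde Ae_n$, so that $|\xi|\approx1$. Up to tangential derivatives, $\dive W$ and $\curl W$ equal $\xi\cdot\partial_{z_n}W$ and $\xi\wedge\partial_{z_n}W$. So $\partial_{z_n}W$ is a linear combination of $\nabla_{z'}W$, $\dive W$ and $\curl W$, whose coefficients are smooth functions of $\tilde A$. We differentiate this relation $k-1$ times, and argue by induction on the number of normal derivatives. With~\eqref{eq:moser}, this gives on $B_1$
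\[\|W\|_{H^k}\lesssim\sum_{|\gamma|\leq k}\|\partial_{z'}^\gamma W\|_{L^2}+\|(W,\dive W,\curl W)\|_{H^{k-1}}+M_k\|W\|_{H^{k_1-1}}.\]
The last two terms are bounded by~\eqref{eq:low}, at the levels $k$ and $k_1$. Taking the supremum over the charts proves~\eqref{eq:energy}. Gronwall's lemma, first for $k=k_1$ and then for any $k$, yields
\begin{equation}\label{eq:final}
E_k+\|Q\|_{k,\beta\rho^2}\lesssim|f|_{k+1,\beta}+M_k|f|_{d,\beta}.
\end{equation}

\paragraph{Existence.}
For $\eps>0$, $J_\eps$ maps $H^{k-1}_{\beta\rho}(\cS)$ to $H^\infty_{\beta\rho}(\cS)$. By Proposition~\ref{prop:ell}, the map $(W,s)\mapsto\nabla Q$ is then bounded from $H^k_{\beta\rho}\times H^k_{\beta\rho}(\cS)$ to $H^k_{\beta\rho}$, and it depends continuously on $t$. So~\eqref{eq:sys} is a linear ordinary differential equation in this space for each $k\geq k_1$, and it has a solution $(W^\eps,s^\eps)$.

By~\eqref{eq:final}, these solutions and their time derivatives are bounded in all the norms, uniformly in $\eps$. Along a sequence $\eps\to0$ they converge to some $(W,s)$, with all space derivatives, uniformly in $t$ and on each chart. For fixed $t$, the $Q^\eps$ are bounded in $H^\infty_{\beta\rho^2}$, and $|Q^\eps-\cE(\fa J_\eps s^\eps)|\leq CG[\tau^2]$ with $C$ independent of $\eps$. By the uniqueness in Proposition~\ref{prop:ell}, they converge on each chart to the function $Q$ associated with $(W,s)$. So the time-integrated form of~\eqref{eq:sys} holds with $\eps=0$. The limit is Lipschitz in time for every norm, hence $C^1$ by the equation.

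Define $w$ by $\partial_tw=W+w\cdot\nabla v$ and $w(0)=0$. Then $\partial_tw(0)=0$, and $s=w\cdot\sn$, since both sides have the same time derivative. By~\eqref{eq:wtt},
\[\dot u:=\partial_t^2w=f-\nabla Q+w\cdot\nabla u\in X_\beta.\]
By Gronwall's lemma, $\|w\|_{k,\beta\rho}$ obeys the bound~\eqref{eq:final}. Using~\eqref{eq:final} at the level $k+1$ for $\nabla Q$, we get~\eqref{eq:tame}.

It remains to compare~\eqref{eq:sys} with~\eqref{eq:approx}. For any $\dot u\in X_\beta$ we have $\dot q=O(G[\tau^2])$ and $w\cdot\nabla q\in H^\infty_{\tau^2\rho^2}$. So the function $\dot q-w\cdot\nabla q$ of~\eqref{eq:good} is the solution of~\eqref{eq:linQ} selected by Proposition~\ref{prop:ell}. By~\eqref{eq:lin}, equation~\eqref{eq:approx} is therefore equivalent to~\eqref{eq:sys} with $\eps=0$. This proves existence, and uniqueness follows from~\eqref{eq:final} with $\eps=0$.
\end{proof}

\section{Construction of the solution}\label{sec:constr}

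\begin{thm}\label{thm:gen}
Let $\Omega$ be a domain with a scale, and assume~\eqref{T} for an admissible pair $(\sigma,\alpha)$. Let $(\sigma',\alpha')$ be an admissible pair with $\sigma\lesssim\sigma'$ and $\alpha\lesssim\alpha'$. Then for some $T>0$, equations \eqref{eq:eta}--\eqref{eq:q} have a solution with
\[u\in X_\alpha,\qquad q\in C^1([0,T];H^\infty_{\alpha\rho^2}),\qquad q(0)=p_0,\qquad|\partial_tq|\lesssim G[\sigma^2],\]
and~\eqref{eq:at} holds. It is the only solution such that $u\in X_{\alpha'}$ and $q(t)-p_0=O(G[\sigma'^2])$ for each $t$. If $\Omega$ is quasiconvex, the maps $\eta(t,\cdot)$ are bi-Lipschitz.
\end{thm}

\begin{proof}
For existence we take $\beta=\alpha$, and drop this index. Let $\theta_{j+1}=\theta_j^{3/2}$, with $\theta_0$ large. We start from $u_0=-\nabla_yp_0$, and put
\[u_{j+1}=u_j-S_{\theta_j}\dot u_j,\]
where $\dot u_j$ and $w_j$ are given by Proposition~\ref{prop:lin} with $u=u_j$ and $f=\Phi(u_j)$. As long as $u_j\in\cB_\alpha$, estimates~\eqref{eq:tameq}, \eqref{eq:tame} and~\eqref{eq:smooth} give, for $k\geq d$,
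\begin{gather}
|\dot u_j|_d+|\Phi(u_j)|_d\leq C|\Phi(u_j)|_{2d},\qquad|\dot u_j|_k+|\Phi(u_j)|_k\leq C_k(1+|u_j|_{k+2d}),\label{eq:NM1}\\
1+|u_{j+1}|_{k+2d}\leq C_k\theta_j^{2d}(1+|u_j|_{k+2d}).\label{eq:NM2}
\end{gather}

\paragraph{Induction.}
Fix an integer $K$ so large that $\lambda=(2d+1)/(K-d)$ satisfies $0<\lambda(1+5d)\leq\frac18$. We claim that for all $j$,
\begin{equation}\label{eq:ind}
u_j\in\cB_\alpha,\qquad|\Phi(u_j)|_{2d}\leq\theta_j^{-1},\qquad1+|u_j|_{K+2d}\leq\theta_j^{5d}.
\end{equation}
Assume this up to the index $j$. Interpolating in~\eqref{eq:NM1} between the levels $d$ and $K$,
\[|\dot u_j|_{3d+1}+|\Phi(u_j)|_{3d+1}\leq C\theta_j^{-(1-\lambda)+5d\lambda}\leq C\theta_j^{-7/8}.\]
So $|u_{j+1}-u_0|_{3d}\leq C\sum_i\theta_i^{-7/8}\leq1$ if $\theta_0$ is large. By~\eqref{eq:approx},
\[\Phi(u_j)-\Phi'(u_j)S_{\theta_j}\dot u_j=-w_j\cdot\nabla\Phi(u_j)+\Phi'(u_j)(I-S_{\theta_j})\dot u_j.\]
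Proposition~\ref{prop:q} and~\eqref{eq:smooth} then give
\[|\Phi(u_{j+1})|_{2d}\leq C\big(|\dot u_j|_{3d}|\Phi(u_j)|_{3d}+\theta_j^{-1}|\dot u_j|_{3d+1}+|\dot u_j|_{3d}^2\big)\leq C\theta_j^{-7/4}.\]
By~\eqref{eq:NM2}, $1+|u_{j+1}|_{K+2d}\leq C\theta_j^{7d}$. Since $\frac74>\frac32$ and $7d<\frac{15}2d$, \eqref{eq:ind} holds at the index $j+1$ when $\theta_0$ is large.

We fix such a $\theta_0$, independent of $T$, with also $1+|u_0|_{K+2d}\leq\theta_0^{5d}$. The function $\Phi(u_0)=\nabla q-\nabla_yp_0$ vanishes at $t=0$, and its time derivative is bounded in $H^{2d}_{\alpha\rho}$ by~\eqref{eq:com} and~\eqref{eq:tameq}. So $|\Phi(u_0)|_{2d}\leq CT$, and~\eqref{eq:ind} holds for $j=0$ if $T$ is small.

\paragraph{Convergence.}
For any $k\geq d$, \eqref{eq:NM2} shows that $\theta_j^{-5d}(1+|u_j|_{k+2d})$ is eventually decreasing, hence bounded. Repeating the interpolation with larger $K$, we get $|\dot u_j|_k\leq C_k\theta_j^{-7/8}$ for every $k$. Thus $u_j$ converges in $X_\alpha$ to some $u\in\cB_\alpha$, and $\Phi(u)=0$. The properties of $q$ are those of Proposition~\ref{prop:q}. If $\Omega$ is quasiconvex, $\eta(t,\cdot)-\mathrm{Id}$ has Lipschitz constant $\lesssim\sup|\Xi|\lesssim T$, so $\eta(t,\cdot)$ is bi-Lipschitz for $T$ small.

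\paragraph{Uniqueness.}
We now take $\beta=\alpha'$, and again drop the index. Let $(\tilde u,\tilde q)$ be a second solution, and $\dot u=\tilde u-u$. The function $\tilde q(0)-p_0$ is harmonic and $O(G[\sigma'^2])$. It is therefore zero, and $\dot u(0)=0$. Let $[0,t_1]$ be the largest interval on which $\dot u$ vanishes, and suppose $t_1<T$.

We work on $[0,t_1+\eps]$. By continuity in time, each norm $|\dot u|_k$ tends to $0$ with $\eps$. Since $2\alpha\leq\alpha'$, we have $|u-u_0|_{3d}\leq\frac12$, so $\tilde u\in\cB_{\alpha'}$ for $\eps$ small. Then $\tilde q$ is the pressure given by Proposition~\ref{prop:q}, and $\Phi(\tilde u)=\Phi(u)=0$. Thus $\dot u$ solves~\eqref{eq:approx} with $f=\Phi'(u)\dot u$, and $|f|_{2d}\lesssim|\dot u|_{3d}^2$ by~\eqref{eq:taylor}. From~\eqref{eq:tame} and interpolation,
\[|\dot u|_d\leq C|\dot u|_{3d}^2\leq C|\dot u|_d^{3/2}|\dot u|_{9d}^{1/2},\]
with $C$ independent of $\eps$. For $\eps$ small this forces $\dot u=0$ on $[0,t_1+\eps]$, a contradiction.
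\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:gen} with the pair $(\sigma,\alpha)$ of Proposition~\ref{prop:weights}, and with $(\sigma',\alpha')=(\kappa,\kappa)$, which is admissible by Lemma~\ref{lem:barrier}. The flow is bi-Lipschitz, and $u\in X_\kappa$. The pressure vanishes on $\cS$ and is $O(\kappa\rho^2)$, so it is continuous on $\overline\Omega$ and zero on $\partial\Omega$. For an ocean, \eqref{eq:log} gives $q+gy_n=O(1+\log(1/\kappa))$. Since $\eta-\mathrm{Id}$ is bounded, the condition at infinite depth holds. So the solution is regular. The statements on $a=\fa|\sn|$ follow from~\eqref{eq:at}. By~\eqref{eq:eta},
\[|D\eta(t,y)-I-tDv_0(y)|\lesssim t^2\alpha(y),\]
and Proposition~\ref{prop:weights} gives the last assertion of the theorem.

Now take any regular solution with the same data, and fix $t$. We have $u\in X_\kappa$, hence $\Xi$, $A-I$ and $\nabla v$ lie in $H^\infty_\kappa$, and $\nabla_yq=-(D\eta)^Tu\in H^\infty_{\kappa\rho}$. Therefore
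\[F:=-\Delta_y(q-p_0)=\tr(\nabla v)^2-\tr(\nabla_yv_0)^2+Pq=O(\kappa^2).\]
The function $q-p_0-GF$ is harmonic, continuous on $\overline\Omega$, and zero on $\partial\Omega$. For a drop it vanishes by the maximum principle. For an ocean it is bounded on horizontal strips, because $\nabla_yq$ is bounded, and it is $o(|y_n|)$ as $y_n\to-\infty$. It then vanishes by the Phragm\'en--Lindel\"of theorem in a half-space. So $q-p_0=O(G[\kappa^2])$, and the uniqueness in Theorem~\ref{thm:gen} applies.
\end{proof}

To illustrate the scope of Theorem~\ref{thm:gen}, consider a drop which is smooth except for a cusp $\{|x'|<x_n^2,\ x_n>0\}$ at the origin. It is quasiconvex, and $\rho=c_0|x|^2$ is a scale. Near the origin, $b=2x_n^4-|x'|^2$ satisfies $b\approx\rho^2$ and $-\Delta b\gtrsim1$, so that $G1\lesssim\rho^2$ and $(1,1)$ is admissible. By Lemma~\ref{lem:harnack}, \eqref{T} then holds for every divergence-free $v_0\in C^\infty(\overline\Omega)$ with $\tr(\nabla v_0)^2\geq c>0$.

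\end{document}
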